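\documentclass[reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Shapes and separation rates of multi-solitons]{Limiting shapes and non-universal separation rates of multi-solitons for the damped nonlinear Klein-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions of
\[
\partial_t^2u-\Delta u+2\alpha\partial_tu+u-|u|^{p-1}u=0
\]
on $\R^d$, with $\alpha>0$, $2\le d\le5$ and energy-subcritical $p>2$, that converge to a sum of any number of signed ground states. In all previously known cases the smallest distance between the solitons is asymptotic to $\log t$. We show that this law is not universal. The distance can be asymptotic to $\kappa\log t$ for $\kappa=\kappa_p:=\max\{\frac2{p+1},\frac1{\sqrt3}\}$, for a dense set of $\kappa\in[\kappa_p,1]$, and for every such $\kappa$ if $d\ge4$. In the other direction, for all but countably many $p<3$, we prove that the centers of every multi-soliton, divided by $\log t$, converge to distinct points, and that $\frac2{p+1}\le\kappa\le1$.
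\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Setting of the problem}
This paper concerns the damped nonlinear Klein-Gordon equation
\begin{equation}\label{DNKG}\tag{DNKG}
\partial_t^2u-\Delta u+2\alpha\partial_tu+u-f(u)=0,\qquad f(u)=|u|^{p-1}u,\qquad x\in\R^d.
\end{equation}
Throughout, $\alpha>0$, $2\le d\le5$, $p>2$, and $p<\frac{d+2}{d-2}$ if $d\ge3$. By \cite{BRS}, the equation defines a continuous local flow for $\vec u=(u,\partial_tu)$ in $\mathcal H=H^1\times L^2$, and a solution can be continued as long as it is bounded in $\mathcal H$.

\subsection{Long-time asymptotics of multi-soliton solutions}
Let $Q$ be the ground state, the positive radial $H^1$ solution of $-\Delta Q+Q=f(Q)$. A multi-soliton is a solution that converges to a sum of receding translates of $\pm Q$. To leading order its centers obey a first-order system in which equal signs attract and opposite signs repel. The basic problem is to describe the motions that result.

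C\^ote, Martel, Yuan and Zhao \cite{CMYZ} found that two solitons always separate according to one law: their distance is asymptotic to $\log t$. The same law governs neighboring solitons in dimension one \cite{CMY}, in the symmetric solutions of C\^ote and Du \cite{CD}, and in Ishizuka's classification of three and four solitons \cite{I2,I3,I4}. That classification also shows that the configuration does not rotate. It uses the fact that, for so few solitons, the total interaction energy is comparable to the strongest single interaction.

For more solitons the interactions can cancel. The simplest example is a regular hexagon of equal signs around a soliton of the opposite sign. This case was singled out as critical in \cite{CD}, and Ishizuka \cite{I5} proved that no planar multi-soliton has this sign pattern. We show that such a hexagon does occur as a part of larger multi-solitons, and that the $\log t$ law then fails. We also show, for almost every $p<3$, that the absence of rotation survives all cancellations.

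\subsection{Main results}
For $z\in(\R^d)^K$ put $r_{jk}=|z_j-z_k|$ and $D(z)=\min_{j\ne k}r_{jk}$.

\begin{definition}
Let $K\ge2$. A global solution of \eqref{DNKG} is a \emph{$K$-soliton solution} if there are $\sigma\in\{\pm1\}^K$ and centers $z(t)$ with $D(z(t))\to\infty$ and
\begin{equation}\label{Ksol}
\Big\|u(t)-\sum_{k=1}^K\sigma_kQ(\cdot-z_k(t))\Big\|_{H^1}+\|\partial_tu(t)\|_{L^2}\to0\qquad(t\to\infty).
\end{equation}
We always use the $C^1$ centers of Subsection \ref{ss:mod}. If $z(t)/\log t\to Y$, we call $Y$ the \emph{limiting shape} and $D(Y)$ the \emph{separation rate} of the solution. We denote by $\mathcal K$ the set of all separation rates, for all $K\ge2$.
\end{definition}

\begin{theorem}[Known results; \cite{CMYZ,CD,I2,I3,I4}]
Every $K$-soliton solution with $K\le4$, and every solution constructed in \cite{CD}, has a limiting shape. Its separation rate is $1$, and the left side of \eqref{Ksol} is $O(t^{-1})$.
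\end{theorem}

Our first result holds for all admissible $d,p,\alpha$. Set
\[
\kappa_p=\max\Big\{\frac2{p+1},\frac1{\sqrt3}\Big\}.
\]

\begin{theorem}\label{thm:rates}
The set $\mathcal K$ has the following properties.
\begin{enumerate}
\item It contains $\kappa_p$ and a dense subset of $[\kappa_p,1]$.
\item It contains $(\frac{\sqrt3}2,1]$ if $d=3$, and $[\kappa_p,1]$ if $d\ge4$.
\item A rate smaller than $1$, approximately $0.958$, occurs for $K=19$.
\end{enumerate}
\end{theorem}

Our second result applies to any number of solitons and any signs. It assumes neither symmetry nor repulsivity.

\begin{theorem}\label{thm:shape}
For each $d$ and $K$ there is a finite set $\mathcal P_K\subset(2,3)$ with the following property. Let $\vec u$ be a $K$-soliton solution, and assume one of the following:
\begin{enumerate}
\item $p\in(2,3)\setminus\mathcal P_K$;
\item $p$ is arbitrary and $\liminf_{t\to\infty}D(z(t))/\log t>\max\{\frac2{p+1},\frac12\}$.
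\end{enumerate}
Then $\vec u$ has a limiting shape $Y$, and $\frac2{p+1}\le D(Y)\le1$.
\end{theorem}

For $d=4,5$ every admissible $p$ is smaller than $3$. Moreover $\kappa_p=\frac2{p+1}$ when $p\le2\sqrt3-1$, which always holds for $d=5$. The two theorems therefore give a complete answer in the following range.

\begin{corollary}
Let $d=5$, or let $d=4$ and $p\le2\sqrt3-1$. For $p$ outside a countable set, every multi-soliton has a limiting shape, and
\[
\mathcal K=\Big[\frac2{p+1},1\Big].
\]
For $d=2,3$ and $p\le2\sqrt3-1$, the same holds with $\mathcal K$ replaced by its closure.
\end{corollary}

\begin{remark}
The decay rate $t^{-1}$ is not universal either. If the separation rate is $\kappa$, the supremum over $[t,t+1]$ of the left side of \eqref{Ksol} is $t^{-\kappa+o(1)}$, and no other choice of centers improves this (Lemma \ref{lem:rem}). For $d\ge3$, our construction gives an interval of rates for a single sign pattern.
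\end{remark}

\begin{remark}
Theorem \ref{thm:rates} follows from a general existence result, Proposition \ref{prop:real}, which needs no symmetry. It also produces the non-square rhombi whose existence was left open in \cite{I4}; see Remark \ref{rem:rhombi}.
\end{remark}

\begin{remark}
We do not know whether Theorem \ref{thm:shape} holds without the separation hypothesis when $p\ge3$ or $p\in\mathcal P_K$. We also do not know whether rates below $1/\sqrt3$ occur when $p>2\sqrt3-1$.
\end{remark}

\subsection{Main difficulties and strategy}
We call the centered hexagon a wheel. Its twelve strongest interactions cancel at every radius, but they determine its shape. It therefore behaves like a body that can translate, rotate and dilate freely. This remains true at radius $\kappa\log t$ with $\kappa>\kappa_p$, although each internal force is then much larger than the forces of size $1/t$ that drive the expansion. At $\kappa=\kappa_p$ a residual attraction reaches size $1/t$.

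We hold the wheel open by chains of equal signs, anchored to a ring of alternating signs. Long chains outside the ring allow us to tune the radius. To obtain a continuum of rates, we join two wheels by a rhombus so that the moment of inertia does not depend on their radius. The resulting motions are unstable on several time scales, and we reach them by shooting.

For Theorem \ref{thm:shape} we cannot list the possible cancellations. For $p<3$, however, the first correction to the interaction energy has a fixed sign and decays roughly like $e^{-(p+1)r/2}$. Differentiating in $p$ shows that it can be cancelled for only finitely many $p$. The centers then follow a gradient flow up to a small relative error. As in \cite{I4}, we divide them by minus the logarithm of the interaction energy and study their moment of inertia. The explicit list of limits used there is not available. We use o-minimality instead, and prove that the normalized trajectory has finite length.

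\subsection{Previous results}
Feireisl \cite{F} constructed the first multi-solitons of \eqref{DNKG} and decomposed bounded solutions along sequences of times. Convergence for the full time limit is known for radial solutions \cite{BRS} and in dimension one \cite{CMY}. The flow near two solitons of opposite signs is described in \cite{IN}. For the energy-critical heat equation, Kim and Merle \cite{KM} found that degenerate configurations of bubbles lead to a different rate of concentration.

The works closest to ours are \cite{I4,I5}. The bound on three-body terms by the Fermat point, and the sign of the second-order pair interaction, appear for $d=2$ in \cite{I5}, which also studies perturbations of the hexagon. Our modulation and energy estimates follow \cite{CMYZ,CD,I2}. Chains of equal or alternating signs were used as members under tension or compression in the stationary constructions of \cite{MPW,AMPW}.

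Theorem \ref{thm:shape} is related to Thom's gradient conjecture, proved in \cite{KMP} for analytic functions and extended in \cite{KP} to polynomially bounded o-minimal structures. Those results do not cover exponential interactions. Our argument borrows control functions from \cite{KMP}, comparison with points of least gradient from \cite{DK}, and the estimate for the speed of a moving definable set from \cite{DD}.

\subsection{Notation}
We write $\langle\cdot,\cdot\rangle$ for the $L^2$ product and $e_1,\dots,e_d$ for the canonical basis. The notation $A\lesssim B$ means $A\le CB$, and $A\sim B$ means $A\lesssim B\lesssim A$. We set
\[
\beta=\frac{d-1}2,\qquad\theta=\frac{p+1}2,\qquad\theta_*=\sqrt3+(2-\sqrt3)\min\{p-2,1\}.
\]
Thus $\sqrt3<\theta_*\le2$, with $\theta_*>\theta$ if $p<3$ and $\theta_*=2$ if $p\ge3$. The number $\theta_1<\theta_*$ is fixed as close to $\theta_*$ as needed.

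\section{Preliminaries}
\subsection{Basic properties of the ground state and its interactions}
Write $Q(x)=q(|x|)$. Both $q(r)$ and $-q'(r)$ equal $c_qr^{-\beta}e^{-r}(1+O(1/r))$, so $|\nabla Q|\lesssim Q\lesssim e^{-|x|}$. The operator $-\Delta+1-f'(Q)$ has exactly one negative eigenvalue $-\nu_0^2$, with a normalized radial eigenfunction $\phi$ satisfying $|\phi|\lesssim Q$. Its kernel is spanned by the $\partial_lQ$, and it is coercive on the orthogonal complement of $\phi$ and the kernel. See \cite[Section 1]{CMYZ} for these facts.

Given $\sigma$ and $z$, put $Q_k=\sigma_kQ(\cdot-z_k)$, $\phi_k=\phi(\cdot-z_k)$ and
\[
R=\sum_kQ_k,\qquad G=f(R)-\sum_kf(Q_k),\qquad X_k(z)=-C_\star^{-1}\langle G,\nabla Q_k\rangle,
\]
where $C_\star=2\alpha\|\partial_1Q\|_{L^2}^2$. Since $p>2$ and $|Q_jQ_k|\lesssim e^{-D}$ for $j\ne k$,
\begin{equation}\label{GL2}
\|G\|_{L^2}+\|(f'(R)-f'(Q_k))Q_k\|_{L^2}\lesssim e^{-D}.
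\end{equation}
The radial function $Q^p*Q$ satisfies $(1-\Delta)(Q^p*Q)=Q^p*Q^p=O(e^{-2r})$. By variation of constants, $C_\star^{-1}Q^p*Q=P(r)+O(e^{-2r})$, also after one differentiation, where
\[
P(r)=c\,r^{1-d/2}K_{d/2-1}(r)
\]
is a decaying solution of $P''+\frac{d-1}rP'=P$. Here $c>0$, because $Q^p*Q\gtrsim q(r+1)$. Hence there is $c_P>0$ with
\begin{equation}\label{Pas}
(-1)^nP^{(n)}(r)=c_Pr^{-\beta}e^{-r}(1+O(1/r)),\qquad0\le n\le3.
\end{equation}
Define
\[
V(z)=-\sum_{j<k}\sigma_j\sigma_kP(r_{jk}),\qquad g(r)=r^{-p\beta}e^{-\theta r}.
\]

\begin{lemma}\label{lem:force}
For large $D$,
\begin{equation}\label{force}
X=-\nabla V-\sum_{j<k}\psi_{\sigma_j\sigma_k}(r_{jk})\nabla r_{jk}+O(e^{-\theta_1D}).
\end{equation}
If $p\ge3$, one can take $\psi_\pm=0$. If $p<3$, then $\psi_\pm(r)=(c_\pm+O(r^{-1/2}))g(r)$ with $c_\pm>0$.
\end{lemma}

\begin{proof}
Fix $k$ and put $h(x)=f(Q_k+x)-f(Q_k)$. Then
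\[
G=\sum_{j\ne k}\big(h(Q_j)-f(Q_j)\big)+T,\qquad T=h\Big(\sum_{j\ne k}Q_j\Big)-\sum_{j\ne k}h(Q_j).
\]
We have $T=0$ if $K=2$. In general $|T|\lesssim\max_i|Q_i|^{p-2}\sum|Q_jQ_l|$, where the sum runs over distinct $j,l\ne k$. Thus
\[
|T\nabla Q_k|\lesssim e^{-(p-1)d_1-d_2-d_3},
\]
where $d_1\le d_2\le d_3$ are the distances from $x$ to the three nearest centers. Let $\gamma\in[\frac\pi3,\pi]$ be the largest angle of their triangle, and let $l,l'$ be the adjacent sides. The Fermat--Torricelli inequality, applied to the projection of $x$ on their plane, gives
\[
(d_1+d_2+d_3)^2\ge l^2+l'^2-2ll'\cos(\gamma+\tfrac\pi3)\ge3D^2.
\]
Also $2d_1+d_2+d_3\ge2D$. A convex combination yields $(p-1)d_1+d_2+d_3\ge\theta_*D$. Hence $T$ contributes $O(e^{-\theta_1D})$.

The part $f'(Q_k)Q_j$ of $h(Q_j)$ contributes $C_\star^{-1}\nabla_{z_k}\langle f(Q_k),Q_j\rangle$. These terms add up to $-\nabla_{z_k}V+O(e^{-2D})$. By rotational symmetry, the rest is the sum in \eqref{force}, with
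\begin{gather*}
\psi_\pm(r)=-C_\star^{-1}\int\Phi_\pm\big(Q,Q(\cdot-re_1)\big)\,\partial_1Q,\\
\Phi_\pm(a,b)=f(a\pm b)-f(a)\mp f(b)\mp f'(a)b.
\end{gather*}
We have $\Phi_\pm(a,0)=0$ and, for $a,b>0$,
\[
0<\partial_b\Phi_\pm=\pm p\big(|a\pm b|^{p-1}-a^{p-1}-b^{p-1}\big)\lesssim\max(a,b)^{p-2}\min(a,b).
\]
So $\Phi_\pm>0$. By integration and Euler's identity,
\begin{equation}\label{Phi}
a\big(\Phi_\pm+a|\partial_a\Phi_\pm|+b|\partial_b\Phi_\pm|\big)\lesssim\max(a,b)^{p-1}\min(a,b)^2.
\end{equation}
If $p\ge3$, this gives $\psi_\pm=O(e^{-\theta_1r})$, which we absorb in the error.

Let $p<3$. Write $x=(\frac r2+y,\sqrt r\,y')$, and let $\bar d=\max(|x|,|x-re_1|)$, so that $\bar d^2\ge\frac{r^2}4+r(|y|+|y'|^2)$. By \eqref{Phi}, the integrand is $O(e^{-\theta r-(2-\theta)(2\bar d-r)})$. The region $|y|+|y'|^2>r^{1/4}$ therefore contributes $O(e^{-\theta r-cr^{1/4}})$. In the remaining region, up to factors $1+O(r^{-1/2})$, both $Q$ and $-\partial_1Q$ equal $q(\frac r2)e^{-y-|y'|^2}$, and $Q(\cdot-re_1)$ equals $q(\frac r2)e^{y-|y'|^2}$. Using \eqref{Phi} again,
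\[
C_\star\psi_\pm(r)=q(\tfrac r2)^{p+1}r^\beta\Big(\int e^{-(p+1)|y'|^2}dy'\int\Phi_\pm(e^{-y},e^y)e^{-y}dy+O(r^{-1/2})\Big).
\]
The last integrand is positive and $O(e^{-(3-p)|y|})$. This proves the lemma.
\end{proof}

\subsection{Basic properties of the dynamics near a sum of solitons}\label{ss:mod}
Suppose that a solution is close to a sum of well separated solitons. The implicit function theorem gives $C^1$ centers such that $(\ep,\eta)=(u-R,\partial_tu)$ satisfies
\begin{equation}\label{orth}
\langle\eta+2\alpha\ep,\nabla Q_k\rangle=0,\qquad1\le k\le K;
\end{equation}
see \cite[Lemma 3.2]{I2}. The centers are locally unique and Lipschitz as functions of $\vec u(t)$. Hence $N=\|(\ep,\eta)\|_{\mathcal H}$ is comparable to the infimum of the left side of \eqref{Ksol} over all centers. The equation reads
\begin{equation}\label{epeq}
\partial_t\ep=\eta+\sum_k\dot z_k\cdot\nabla Q_k,\qquad
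\partial_t\eta=\Delta\ep-\ep+f(R+\ep)-f(R)-2\alpha\eta+G.
\end{equation}
Put $\nu^\pm=-\alpha\pm\sqrt{\alpha^2+\nu_0^2}$ and $a_k^\pm=\langle\eta-\nu^\mp\ep,\phi_k\rangle$.

\begin{lemma}\label{lem:mod}
As long as $N+1/D$ is small enough,
\begin{equation}\label{zeq}
|\dot z-X(z)|\lesssim N^2+e^{-\theta_1D},\qquad|\dot a^\pm-\nu^\pm a^\pm|\lesssim N^2+e^{-D}.
\end{equation}
Moreover, there is a functional $\mathcal G$ such that
\begin{equation}\label{Geq}
|\mathcal G|\lesssim N^2\lesssim\mathcal G+C|a^+|^2,\qquad
\dot{\mathcal G}\le-cN^2+C\big(|a^+|^2+e^{-2D}\big).
\end{equation}
\end{lemma}

\begin{proof}
Differentiate \eqref{orth}, and use \eqref{epeq}, \eqref{GL2} and $(-\Delta+1-f'(Q_k))\nabla Q_k=0$. This gives
\[
C_\star\dot z_k+\langle G,\nabla Q_k\rangle=O\big(N^2+Ne^{-D}+(N+e^{-(\theta_1-1)D})|\dot z|\big).
\]
Hence $|\dot z|\lesssim N^2+e^{-D}$, and the first estimate follows. The second follows in the same way from $\nu^++\nu^-=-2\alpha$ and $\nu^+\nu^-=-\nu_0^2$.

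Let $B=\int|\nabla\ep|^2+\ep^2-f'(R)\ep^2$. Localizing near each center, we have, for any fixed $\lambda>0$ and large $D$,
\[
B+\lambda\sum_k|\langle\ep,\nabla Q_k\rangle|^2+C\sum_k\langle\ep,\phi_k\rangle^2\ge c_\lambda\|\ep\|_{H^1}^2.
\]
By \eqref{orth}, it follows that $B+\|\eta\|_{L^2}^2+C|a^+|^2+C|a^-|^2\gtrsim N^2$. With $F(u)=\frac{|u|^{p+1}}{p+1}$ and a small $\mu>0$, set
\[
\mathcal G_0=\int|\nabla\ep|^2+\ep^2+\eta^2-2\big(F(R+\ep)-F(R)-f(R)\ep\big)+2\mu\ep\eta+2\alpha\mu\ep^2.
\]
Then $\mathcal G_0=B+\|\eta\|_{L^2}^2+O(\mu N^2+N^3)$, and \eqref{epeq} gives
\[
\dot{\mathcal G}_0=-(4\alpha-2\mu)\|\eta\|_{L^2}^2-2\mu B+O(N^3+Ne^{-D}).
\]
Since $\nu^-<0$, the functional $\mathcal G=\mathcal G_0+C'|a^-|^2$ satisfies \eqref{Geq} for large $C'$.
\end{proof}

\begin{lemma}\label{lem:rem}
For every $K$-soliton solution and large $t$,
\[
N\lesssim e^{-D},\qquad\dot z=X(z)+O(e^{-\theta_1D}),\qquad\sup_{[t,t+1]}N\gtrsim q(D(z(t))).
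\]
\end{lemma}

\begin{proof}
Since $\dot z\to0$, the function $h=e^{-2D}$ satisfies $\dot h=o(h)$. Let $\Theta=|a^+|^2-\delta\mathcal G-Mh$. Choose $\delta$ and $\tau$ small, and then $M$ large. By Lemma \ref{lem:mod}, for large $t$,
\[
\dot\Theta\ge\tfrac12\nu^+|a^+|^2+\tfrac12c\delta N^2-Ch\ge\tau\Theta.
\]
As $\Theta\to0$, we get $\Theta\le0$. Now \eqref{Geq} gives $\dot{\mathcal G}\le-\tau\mathcal G+Ch$, so $\mathcal G\lesssim h$ and $N^2\lesssim h$. This proves the first two assertions.

For the third, take any sequence $t_n\to\infty$. Along a subsequence, a fixed center $z_k$ has a neighbor at distance $D$, and locally uniformly in $x$,
\[
\frac{G(z_k+x)}{q(D)}\to f'(Q(x))\sum_{j\ne k}b_je^{x\cdot u_j},\qquad
b_j=\lim\frac{\sigma_jq(r_{jk})}{q(D)},\quad u_j=\lim\frac{z_j-z_k}{r_{jk}}.
\]
The convergence is uniform on $[t_n,t_n+1]$. Some $b_j$ is nonzero, and the $u_j$ with $b_j\ne0$ are at mutual distance at least $1$. So the limit is not zero. Test the second equation in \eqref{epeq} against a fixed function translated to $z_k(t_n)$, and integrate over $[t_n,t_n+1]$. This shows that $\sup N=o(q(D))$ is impossible along the sequence.
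\end{proof}

\section{Construction of multi-soliton solutions containing wheels}
\subsection{Interactions within a wheel}
A \emph{wheel} of radius $r$ consists of the six vertices of a regular hexagon of side $r$ in $\R^d$, called the \emph{rim}, and its center, called the \emph{hub}. The rim has one sign and the hub has the other. The twelve pairs at distance $r$ are its \emph{bars}. Put $\epsilon_b=1$ for the six bars through the hub and $\epsilon_b=-1$ for the other six. The contribution of the bars to $V$ is
\[
U=\sum_b\epsilon_bP(r_b).
\]
Wheels form a submanifold $\M_0$ of $(\R^d)^7$. Its tangent space consists of the infinitesimal similarities of the plane of the wheel, and of the displacements orthogonal to this plane that depend affinely on the point. Its normal space accordingly splits as $E_1\oplus E_2$, into displacements within the plane and orthogonal to it.

\begin{lemma}\label{lem:wheel}
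We have $\nabla U=0$ on $\M_0$. At a wheel of large radius $r$, the Hessian $\nabla^2U$ vanishes on the tangent space and preserves $E_1$ and $E_2$. In orthonormal frames moving with the wheel,
\[
\nabla^2U|_{E_1}=P''(r)\big(A_1+O(1/r)\big),\qquad\nabla^2U|_{E_2}=\frac{P'(r)}rA_2,
\]
where $A_1,A_2$ are fixed invertible symmetric matrices.
\end{lemma}

\begin{proof}
The unit vectors $n_j$ from the hub to the rim satisfy $n_{j-1}+n_{j+1}=n_j$ and $\sum n_j=0$. Hence $\sum_b\epsilon_b\nabla r_b=0$. So $\nabla U=0$ on $\M_0$, and the Hessian annihilates tangent vectors. For a displacement $\xi$ and a bar $b=\{j,k\}$, let $l_b=dr_b(\xi)$, and let $\xi_b^\perp$ be the part of $\xi_j-\xi_k$ orthogonal to the bar. Then
\[
\nabla^2U(\xi,\xi)=P''(r)\sum_b\epsilon_bl_b^2+\frac{P'(r)}r\sum_b\epsilon_b|\xi_b^\perp|^2.
\]
There are no cross terms between planar and orthogonal displacements.

On planar displacements, the kernel of $\xi\mapsto l$ consists of rigid motions, because the wheel is made of triangles. The image has dimension $14-3=11$, so it is the hyperplane $\sum\epsilon_bl_b=0$. On this hyperplane the null space of the form $\sum\epsilon_bl_b^2$ consists of the constant vectors, which come from dilations. Thus this form is nondegenerate on $E_1$.

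In each orthogonal direction, subtract the displacement of the hub. The second sum becomes $\sum_j\xi_j^2-\sum_j(\xi_{j+1}-\xi_j)^2$, with eigenvalues $2\cos\frac{\pi m}3-1$, $m\in\mathbb Z/6\mathbb Z$. These vanish only for $m=\pm1$, that is, on affine displacements. Thus this form is nondegenerate on $E_2$.
\end{proof}

\subsection{Realization of balanced configurations}
Consider signs $\sigma$ and a configuration $Y\in(\R^d)^K$ containing a possibly empty family of disjoint wheels, with radii $\rho_i\in[\kappa_p,1)$. A wheel is \emph{taut} if $\rho_i=\kappa_p$. Let $\M$ be the manifold of configurations in which these groups of points are wheels. It is invariant under dilations. We write $\nabla^\M$ for the gradient on $\M$.

\begin{definition}\label{def:bal}
We call $(\sigma,Y)$ \emph{balanced} if the following hold.
\begin{enumerate}
\item Any two points that do not belong to the same wheel are at distance at least $1$. Such pairs at distance $1$ are called \emph{edges}.
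\item Let $(r_e)_{e\in\mathcal E}$ be the lengths of the edges and the radii of the taut wheels, regarded as functions on $\M$. The vectors $\nabla^\M r_e(Y)$ are linearly independent.
\item We have $Y=\sum_e\omega_e\nabla^\M r_e(Y)$, where $\sigma_j\sigma_k\omega_e<0$ for each edge $e=\{j,k\}$, and $\omega_e<0$ for each taut wheel.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:real}
Every balanced configuration is the limiting shape of a $K$-soliton solution.
\end{proposition}

\begin{proof}
Put $\kappa=D(Y)$, $\ell_e=r_e(Y)$ and $s=\log t$. We use a small $\delta>0$ depending only on $Y$ and $p$, a number $\lambda\in(0,\frac12)$, and a small $\delta_0>0$. All terms $o(1)$ refer to $t\to\infty$ and are uniform in the region \eqref{region} below.

\emph{Step 1: Coordinates.} For an edge $e=\{j,k\}$ put $F_e=\sigma_j\sigma_kP'$. For a taut wheel put
\[
F_e(r)=-6(c_++c_-)g(r)\ \text{ if }\theta<\sqrt3,\qquad
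F_e(r)=6\sqrt3\,P'(\sqrt3r)\ \text{ if }\theta\ge\sqrt3.
\]
By the sign conditions, in all cases $F_e(r)=(1+o(1))\omega_ec_er^{\gamma_e}e^{-r/\ell_e}$ for some $c_e>0$ and $\gamma_e\in\R$. With $L_e(s)=\ell_e(s+\gamma_e\log(\ell_es)+\log c_e)$ we get, for bounded $x$,
\begin{equation}\label{Fe}
tF_e(L_e+x)=\omega_ee^{-x/\ell_e}+o(1).
\end{equation}

Write $z=\zeta+h$, where $\zeta$ is the nearest point of $\M$. The normal vector $h$ has one component $h_i$ for each wheel. Let $\Pi$ be the orthogonal projection onto
\[
Z=\{\xi\in T_Y\M:\ dr_e(\xi)=0\text{ for all }e\in\mathcal E\}.
\]
By Definition \ref{def:bal}, $\Pi Y=0$, and $\zeta\mapsto((r_e(\zeta))_e,\Pi\zeta)$ is a chart of $\M$ near $Y$. It is homogeneous of degree one, so it is a chart on a conic neighborhood. Set $x_e=r_e(\zeta)-L_e(s)$ and $y=\Pi\zeta$. We work in the region
\begin{equation}\label{region}
|x|\lesssim\delta_0,\qquad|y|\lesssim s^\lambda,\qquad|h_i|\lesssim t^{\rho_i-1+\delta},\qquad N\lesssim t^{-\kappa+\delta}.
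\end{equation}
Expanding the inverse chart and using $\lambda<\frac12$, we find
\begin{equation}\label{zeta}
\zeta=sY+y+O(\log s).
\end{equation}
In particular, $e^{-r_{jk}(z)}=t^{-r_{jk}(Y)+o(1)}$.

\emph{Step 2: Equations.} Since $\kappa\ge1/\sqrt3$ and $\theta_1>\sqrt3$, the errors in \eqref{force} and in the first estimate of \eqref{zeq} are $O(t^{-1-\delta})$. For the potential $U_i$ of the bars of the $i$-th wheel, \eqref{Pas} and Lemma \ref{lem:wheel} give
\[
\nabla U_i(z)=\nabla^2U_i(\zeta)h_i+O\big(t^{-\rho_i+o(1)}|h_i|^2\big)=\nabla^2U_i(\zeta)h_i+O(t^{-1-\delta}).
\]
A force $P'(r_{jk})$ is $O(t^{-1-\delta})$ when $r_{jk}(Y)>1$, and a force $\psi_\pm(r_{jk})$ is $O(t^{-1-\delta})$ when $r_{jk}(Y)>\kappa_p$. The forces that remain are $P'$ on the edges and, in each taut wheel, $\psi_\pm$ on the twelve bars and $P'$ on the six short diagonals. By \eqref{Fe}, they are $O(1/t)$. We may thus evaluate their directions $\nabla r_{jk}$ at $\zeta$, with an error $O(t^{-1-\delta})$.

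On $\M$, the bars of a taut wheel have length $r_e$ and its short diagonals have length $\sqrt3r_e$. So the tangential parts of its remaining forces are exact multiples of $\nabla^\M r_e$, with total coefficient $(1+o(1))F_e(r_e)$. In the borderline case $\theta=\sqrt3$ we use here that $g(r)=o(P(\sqrt3r))$.

The differential of $z\mapsto\zeta$ annihilates the normal space at $\zeta$, which contains $\nabla^2U_i(\zeta)h_i$. It differs by $O(|h|)$ from the orthogonal projection onto $T_\zeta\M$. Therefore
\begin{align}
\frac{d\zeta}{ds}&=\sum_e\big(\omega_ee^{-x_e/\ell_e}+o(1)\big)\nabla^\M r_e(\zeta)+O(t^{-\delta}),\label{zetaeq}\\
\dot h_i&=-\nabla^2U_i(\zeta)h_i+O(1/t),\label{heq}
\end{align}
where the $o(1)$ are scalars. Since $\dot\zeta=O(1/t)$, equation \eqref{heq} also holds in the moving frames of Lemma \ref{lem:wheel}.

Let $\mathsf G$ be the Gram matrix of the vectors $\nabla^\M r_e(Y)$. It is positive definite, and Euler's identity gives $\mathsf G\omega=\ell$. Hence \eqref{zetaeq} yields
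\begin{equation}\label{xeq}
\frac{dx}{ds}=-\mathsf G\operatorname{diag}(\omega_e/\ell_e)\,x+O(\delta_0^2)+o(1).
\end{equation}
Next, $\Pi\nabla^\M r_e$ is homogeneous of degree zero and vanishes at $Y$. By \eqref{zeta}, its value at $\zeta$ is $s^{-1}(H_ey+O(\log s))$, where $H_e$ is the Hessian of $r_e$ on $\M$ at $Y$, restricted to $Z$. With the symmetric operator $H=\sum\omega_eH_e$, we obtain
\begin{equation}\label{yeq}
s\frac{dy}{ds}=\big(H+O(\delta_0)+o(1)\big)y+O(\log s).
\end{equation}
Choose $\lambda$ outside the spectrum of $H$, and consider the blocks of variables
\[
\delta_0^{-1}\mathsf G^{-1/2}x,\qquad s^{-\lambda}y,\qquad t^{1-\rho_i-\delta}h_i|_{E_1},\qquad t^{1-\rho_i-\delta}h_i|_{E_2},\qquad t^{\kappa-\delta}a^+.
\]
By \eqref{heq}--\eqref{yeq}, \eqref{zeq} and Lemma \ref{lem:wheel}, each block $\xi$ satisfies
\[
\dot\xi=\mu(t)\big(A\xi+O(\delta_0)+o(1)\big),
\]
with $\mu>0$ and with $A$ constant, symmetric and invertible. For $h_i$ we have used that $\mu=t^{-\rho_i+o(1)}$, whereas the rescaled forcing is $O(t^{-\rho_i-\delta})$.

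Diagonalize each $A$. Fix $\delta_0$ small and then $T$ large. We obtain scalar coordinates $\xi_m$ for $(z,a^+)$ and constants $\lambda_m\ne0$ such that
\begin{equation}\label{cube}
|\dot\xi_m-\mu_m\lambda_m\xi_m|\le\tfrac12\mu_m|\lambda_m|
\end{equation}
whenever $t\ge T$, $\max_m|\xi_m|\le1$ and $N\lesssim t^{-\kappa+\delta}$.

\emph{Step 3: Shooting.} At time $T$ set $\xi_m=0$ when $\lambda_m<0$, and let the remaining coordinates range over their cube $\mathcal C=[-1,1]^n$. This determines $z(T)$ and $a^+(T)$. Take $\ep(T)=0$. Choose $\eta(T)$ in the span of the $\phi_k$ and $\partial_lQ_k$ so that \eqref{orth} holds and $a^+(T)$ has the prescribed value. These functions are almost orthogonal, so $\eta(T)$ is unique, depends continuously on the parameters, and satisfies $N(T)\lesssim|a^+(T)|$.

As long as $\max|\xi_m|\le1$, \eqref{Geq} gives $\dot{\mathcal G}+\tau\mathcal G\lesssim t^{-2\kappa+2\delta}$ for some $\tau>0$. Hence $N\lesssim t^{-\kappa+\delta}$, with a constant independent of $T$. So the solution and its decomposition persist, and \eqref{cube} applies.

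By \eqref{cube}, the faces $|\xi_m|=1$ with $\lambda_m<0$ are never reached, and those with $\lambda_m>0$ are crossed transversally outward. If every solution reached such a face, the exit time would be continuous on $\mathcal C$. The exit point would then define a retraction of $\mathcal C$ onto $\partial\mathcal C$, contradicting Brouwer's theorem. Thus some solution satisfies \eqref{region} for all $t\ge T$. By \eqref{zeta}, a time translate of it has limiting shape $Y$.
\end{proof}

\begin{remark}\label{rem:rhombi}
A rhombus with unit sides, alternating signs and both diagonals longer than $1$ is balanced, with $\omega_e=\frac12$. So every angle $\varphi\in(\frac\pi6,\frac\pi3)$ in the classification of \cite{I4} occurs.
\end{remark}

\section{Balanced configurations with prescribed separation}
If $z_+,z_-$ are opposite rim points of a wheel with hub $z_0$, then
\begin{equation}\label{inertia}
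\sum_{k\in\text{wheel}}|z_k|^2=3|z_+|^2+3|z_-|^2+|z_0|^2.
\end{equation}
In Definition \ref{def:bal}(3), a wheel can therefore be replaced by weights $3,3,1$ at these three points. We first build a structure that supports two points of weight $3$.

\subsection{Frames}
Fix $A_0\in(\frac12,2)$ and a large multiple $k$ of $3$. Put $n=\frac{4k}3$ and $x_*=\frac13+\frac{A_0}k$. Consider planar chains
\[
y_0=(a,0),\ y_1,\ \dots,\ y_{2k}=(0,b),\qquad|y_{i+1}-y_i|=1.
\]
Let $y^*$ be the chain made of two straight pieces, with
\[
y_0^*=k(1+x_*,0),\qquad y_k^*=k\big(1,\sqrt{1-x_*^2}\big),\qquad y_{2k}^*=k\big(0,\sqrt{1-x_*^2}\big).
\]
Given a chain near $y^*$ and integers $J_1,J_2\ge0$, add to it
\begin{itemize}
\item a \emph{tie}, consisting of the points $(a-i)e_1$, $1\le i\le n$;
\item two \emph{tails}, consisting of the points $(a+i)e_1$, $1\le i\le J_1$, and $y_k+iy_k/|y_k|$, $1\le i\le J_2$.
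\end{itemize}
Reflect everything in both axes. We call the result a \emph{frame}. The four copies of the chain form a \emph{ring} with $8k$ edges, close to a hexagon. The ties end at the \emph{tips} $\pm Ae_1$, where $A=a-n$ is close to $A_0$. Give the sign $+$ to the ties and to $\pm y_0$, and let the signs alternate along the ring and the tails.

For $y^*$ and large $k$, all angles between adjacent straight pieces exceed $70^\circ$. Nonadjacent pieces are at distance $\gtrsim k$, except for the two ties, which are at distance $2A_0>1$. Hence, for chains close enough to $y^*$, any two nonconsecutive points of the frame are at distance greater than $1$, uniformly in $J_1,J_2$. The ring lies in $\{\frac k2\le|y|\le2k\}$, and the tails lie outside it.

\begin{lemma}\label{lem:frame}
There are frames, with chain arbitrarily close to $y^*$, such that
\begin{equation}\label{frameeq}
m_y\,y=\sum_{|y'-y|=1}\omega_{yy'}(y-y')\quad\text{for every point }y,
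\end{equation}
where $\omega_{yy'}=\omega_{y'y}$ and $\sigma_y\sigma_{y'}\omega_{yy'}<0$. Here $m_y=m$ at the tips and $m_y=1$ elsewhere. One can require either {\rm(a)} $m=3$, or {\rm(b)} $m>3$ and $A=A_0$.
\end{lemma}

\begin{proof}
(a) Regard $\mathcal I=\frac12\sum m_y|y|^2$ as a function of the chain. Let $J_1,J_2\to\infty$ with $J_1^2/(2J_2^2)\to\mu:=x_*/\sqrt{2-x_*^2}$. Up to an additive constant,
\[
\frac{\mathcal I}{2J_2^2}\longrightarrow\mu a+|y_k|\qquad\text{in $C^1$ near }y^*.
\]
Write $y_k=(\xi,k\sqrt{1-x^2})$ with $x>0$. Then $\xi\le k$ and $a\le\xi+kx$, so
\[
\mu a+|y_k|\le k\big(\mu(1+x)+\sqrt{2-x^2}\big).
\]
Equality requires both halves of the chain to be straight and the second to be horizontal. The right side has its unique maximum at $x=x_*$. Thus $y^*$ is a strict local maximum of the limit, and $\mathcal I$ has local maxima converging to $y^*$.

The length constraints are independent at $y^*$. Indeed, the coefficients of a linear relation vanish on the two nonparallel edges at $y_k^*$, and then along both halves. So the rescaled Lagrange multipliers converge to those of the limit problem. These are constant on each half. They are positive, because $y_k^*$ is a positive combination of $y_k^*-y_{k-1}^*$ and $y_k^*-y_{k+1}^*$.

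On an edge of a tail, let $\omega$ be the sum of $|y|$ over the points beyond that edge. On an edge of a tie, let $-\omega$ be the sum of $m_y|y|$ over the points on its inner side. Then \eqref{frameeq} holds on the tails and ties. On the ring it is the Lagrange system, completed at the points on the axes by symmetry. All signs are as required.

(b) Fix $a=n+A_0$ and $J_1=0$, and let $J_2\to\infty$. The limit function is now $|y_k|$. Since $|y_k-y_0|\le k$, we have $|y_k|^2\le k^2-a^2+2a\xi\le k^2-a^2+2ak$, with equality only at $y^*$. As before, we obtain \eqref{frameeq} except at $\pm y_0$ and on the ties, with ring coefficients tending to $+\infty$. The equation at $y_0$ now defines the coefficient of the outermost edge of the tie:
\[
\omega=a-2\omega_{y_0y_1}\,e_1\cdot(y_0-y_1)\to-\infty.
\]
The equations along the tie define its other coefficients in turn, and these also tend to $-\infty$. The equation at the tip defines $m$, and $m\to+\infty$.
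\end{proof}

We shall attach frames to wheels only at their tips. Then, in any linear relation among the gradients in Definition \ref{def:bal}(2), \emph{the coefficients of all edges of the frames vanish}. Indeed, all other points of a frame move freely in $\M$. So the coefficients vanish on the tails, starting from their free ends; then on the ring, starting from $y_k$ and its reflections; and then on the ties, starting from $\pm y_0$.

\subsection{Proof of Theorem \ref{thm:rates}}
The rate $1$ occurs for two solitons. For the other rates, it suffices by Proposition \ref{prop:real} to find balanced configurations.

\begin{proof}[Proof of (1)]
Let $A_0\in(\kappa_p,1)$, and take a frame from Lemma \ref{lem:frame}(a). In its plane, add a wheel with hub $0$ that has the tips as opposite rim points. Its radius $A$ is arbitrarily close to $A_0$. The wheel lies in $\{|y|\le A\}$ and the rest of the frame lies in $\{|y|\ge A+1\}$. So Definition \ref{def:bal}(1) holds, with no new edges. Condition (2) was checked above. Condition (3) follows from \eqref{frameeq} and the differential of \eqref{inertia}. Hence $A\in\mathcal K$.

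For $A_0=\kappa_p$, use Lemma \ref{lem:frame}(b) instead. The wheel is taut, and its radius $r$ has nonzero differential, so condition (2) still holds. For $\xi\in T_Y\M$ we have $Y_+\cdot\xi_++Y_-\cdot\xi_-=2A\,dr(\xi)$. Thus \eqref{frameeq} and \eqref{inertia} give
\[
Y\cdot\xi=\sum_{\text{edges}}\omega_e\,dr_e(\xi)-2(m-3)A\,dr(\xi).
\]
The last coefficient is negative, so $\kappa_p\in\mathcal K$.
\end{proof}

\begin{proof}[Proof of (2)]
If $d\ge4$, let $\rho\in(\kappa_p,1)$, $v=e_4$ and $B'=1/\sqrt2$. If $d=3$, let $\rho\in(\frac{\sqrt3}2,1)$, $v=e_2$ and $B'\in(\frac12,\frac\rho{\sqrt3})$. Put $B=\sqrt{1-B'^2}\ge B'$ and $A_0=\sqrt{\rho^2+B^2}$.

Take the wheel parallel to the $(e_1,e_2)$-plane with hub $Be_3$ and opposite rim points $Y_\pm=Be_3\pm\rho e_1$. Add its image under $y\mapsto-y$, and the two points $\pm B'v$. Give the hubs the sign $-$ and all other points the sign $+$. The hubs and the points $\pm B'v$ form an alternating rhombus with unit sides.

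The wheels are at distance $2B>1$, and $2B'>1$. The squared distance from $\pm B'v$ to a rim point is $1+\rho^2$ if $d\ge4$, and at least $1+\rho^2-\sqrt3\rho B'>1$ if $d=3$. All sixteen points lie in $\{|y|\le A_0\}$. Hence ties going radially outward from the four points $\pm Y_+,\pm Y_-$ create no further distance $\le1$ with these sixteen points. Different ties are at distance at least $\min(2\rho,2B)>1$.

Take two frames from Lemma \ref{lem:frame}(a), with parameters $k$ and $6k$, and with tip distances $A_+$ and $A_-$ very close to $A_0$. Move the first wheel slightly, by a rigid motion of the $(e_1,e_3)$-plane, so that $|Y_\pm|=A_\pm$. Move the second wheel symmetrically, and adjust $B'$ so that the rhombus keeps unit sides. The strict inequalities above persist. Place the two frames in the planes spanned by $Y_+,e_2$ and by $Y_-,e_2$, with tips $\pm Y_+$ and $\pm Y_-$.

These planes meet along $\R e_2$. The ties and tails of each frame lie on rays from the origin whose angles with the other plane are bounded below, uniformly for large $k$. The two rings lie in $\{\frac k2\le|y|\le2k\}$ and $\{3k\le|y|\le12k\}$. So for large $k$ the frames are at distance greater than $1$ from each other, and Definition \ref{def:bal}(1) holds.

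For condition (2) only the rhombus remains to be considered, and its two edges at each free point $\pm B'v$ are not parallel. With coefficient $\frac12$ on each edge, the rhombus satisfies \eqref{frameeq} with weight $1$ at all four vertices. Together with \eqref{frameeq} for the frames and \eqref{inertia}, this gives condition (3). Hence $\rho\in\mathcal K$. The same two frames serve for all nearby values of $\rho$.
\end{proof}

\begin{proof}[Proof of (3)]
Identify a plane in $\R^d$ with $\mathbb C$. Choose $\gamma\in(0,\frac\pi{12})$ with
\[
(4\cos\gamma-1)\sin\gamma=\sin(\tfrac\pi3-2\gamma).
\]
Such a root exists, since the difference of the two sides changes sign. Put $a=2\cos\gamma$, $b=2\cos(\frac\pi6-\gamma)$ and $\rho=a-1\approx0.958$. Give the sign $+$ to $\rho e^{ij\pi/3}$ and $ae^{ij\pi/3}$, and the sign $-$ to $0$ and $be^{i(2j+1)\pi/6}$, for $0\le j\le5$.

Since $a^2+b^2-\sqrt3ab=1$, this is a wheel joined by six unit edges to an alternating ring of twelve unit edges. The squared distance from $\rho$ to $be^{i\pi/6}$ is $2-2\sin(\frac\pi6-\gamma)>1$, so there are no other edges. Put $\omega=-\rho$ on the six radial edges and $\omega=b/(2\sin\gamma)$ on the ring. With the latter value, the balance equations on the ring are
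\[
b=\omega(2b-\sqrt3a)=2\omega\sin\gamma,\qquad a+\rho=\omega(2a-\sqrt3b)=2\omega\sin(\tfrac\pi6-\gamma).
\]
Both hold, the second by the choice of $\gamma$. The equations at the rim hold by the choice of the radial coefficient. Independence follows because the two edges at each negative point of the ring are not parallel.
\end{proof}

\section{Long-time behavior of general $K$-soliton solutions}
In this section, \emph{definable} means definable with parameters in the Pfaffian closure of the real exponential field. This structure is o-minimal: its definable subsets of $\R$ are finite unions of points and intervals \cite{S}. It contains every solution on an interval of a scalar equation $y'=H(r,y)$ with $H$ definable and $C^1$. In particular $P$ is definable on $(1,\infty)$, because $y=P'/P$ solves $y'=1-y^2-\frac{d-1}ry$.

We use three standard facts from \cite{vdD}.
\begin{itemize}
\item A definable function of one variable is eventually $C^1$ and monotone.
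\item A definable family of nonempty sets has a definable selection.
\item The domain of a definable map splits into finitely many cells on which the map is $C^1$. On the open cells one can require its partial derivatives to have constant signs.
\end{itemize}

\subsection{A gradient inequality for the interaction energy}
For $p<3$ set
\[
W(z)=V(z)-\sum_{j<k}b_{\sigma_j\sigma_k}\,g(r_{jk}),\qquad b_\pm=c_\pm/\theta>0.
\]
By Lemmas \ref{lem:force} and \ref{lem:rem}, every $K$-soliton solution satisfies
\begin{equation}\label{Weq}
\dot z=-\nabla W(z)+O\big(D^{-1/2}g(D)\big).
\end{equation}

\begin{lemma}\label{lem:loj}
For every $p$, all signs and large $D$,
\begin{equation}\label{lojV}
|V|\lesssim|\nabla V|+e^{-3D}.
\end{equation}
Moreover, there is a finite set $\mathcal P_K$, depending only on $d$ and $K$, such that for $p\in(2,3)\setminus\mathcal P_K$, all signs and large $D$,
\begin{equation}\label{lojW}
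|W|+g(D)\lesssim|\nabla W|.
\end{equation}
\end{lemma}

\begin{proof}
Dividing by a constant, we may assume that $P$ does not depend on $p$. We treat $b=(b_+,b_-)\in(0,\infty)^2$ as a free parameter. Call $p\in(2,3)$ \emph{exceptional} if, for some number of points between $2$ and $K$, some signs, some $b$ and some $M$, there is a sequence of configurations with
\begin{equation}\label{exc}
D\to\infty,\qquad|z|\le MD,\qquad|W|+|\nabla W|=o(g(D)).
\end{equation}
The set $\mathcal P_K$ of exceptional exponents is definable.

\emph{Step 1: $\mathcal P_K$ is finite.} Otherwise \eqref{exc} holds for all $p$ in a compact interval $I$ of positive length, with fixed signs, a fixed $M$, and a definable $C^1$ function $b(p)$. Let $z(p,r)$ be a definable minimizer of $(|W|+|\nabla W|)/g(r)$ on $\{D=r,\ |z|\le Mr\}$. For each $p$ the minimum tends to $0$ as $r\to\infty$, since it is eventually monotone.

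After shrinking $I$, we may assume on $I\times[r_0,\infty)$ that the minimum is continuous and monotone in $r$, and that $z$ is $C^1$ with coordinates monotone in $p$. By Dini's theorem the convergence is uniform on $I$. Also $\int_I|\partial_pz|\,dp\lesssim r$.

For fixed $z$ and $b$, since $\partial_pg(r)=-(\frac r2+\beta\log r)g(r)$, we have
\[
\partial_pW=\sum_{j<k}b_{\sigma_j\sigma_k}\Big(\frac{r_{jk}}2+\beta\log r_{jk}\Big)g(r_{jk})\gtrsim Dg(D).
\]
Moreover $|\partial_bW|\lesssim g(D)$. Thus $h(p,r)=W(z(p,r))/g(r)$ satisfies, uniformly on $I$,
\[
h=o(1),\qquad\partial_ph\ge cr-o(r)-o(1)|\partial_pz|.
\]
Integrating over $I$ gives a contradiction as $r\to\infty$.

\emph{Step 2: The inequalities.} Suppose that $|\nabla W|=o(|W|+g(D))$ along a sequence with $D\to\infty$. Pass to a subsequence on which every $r_{jk}/D$ converges in $[1,\infty]$. Group $j$ and $k$ together when the limit is finite. Interactions between different groups are $O(e^{-3D})$. Among the groups with at least two points, keep one for which its own value of $|W|+g(D)$ is largest. It satisfies the same relation and, after translation, $|z|\le MD$ for some $M$.

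Minimizing $|\nabla W|/(|W|+g(D))$ as in Step 1, we obtain a definable curve $z(r)$ with
\[
D=r,\qquad|z|\le Mr,\qquad|\nabla W|=o(|W|+g(r)).
\]
The coordinates of $z'$ are eventually monotone, so $z'$ is bounded. Hence $w(r)=W(z(r))$ satisfies $w'=o(|w|+g)$. The ratio $w/g$ has a limit in $[-\infty,\infty]$. If this limit is not zero, then $w'/w\to0$, which contradicts $|w|\lesssim e^{-r}$. If it is zero, then \eqref{exc} holds and $p\in\mathcal P_K$. This proves \eqref{lojW}.

If \eqref{lojV} fails, the same reduction gives a definable curve on which $V\ne0$ and $|\nabla V|=o(|V|)$. This again contradicts $|V|\lesssim e^{-r}$.
\end{proof}

\subsection{Finite length of normalized trajectories}
Let $\Omega$ be a bounded open definable subset of a Euclidean space. For large $s$ let $S_s=\{y\in\Omega:H(y,s)=0\}$, where $H$ is definable and $C^1$, and $\nabla_yH\ne0$ on $S_s$. We write $\xi^\top$ for the projection of a vector $\xi$ onto the tangent space of $S_s$ at the point considered.

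\begin{proposition}\label{prop:length}
If $Y(s)\in S_s$ is a $C^1$ curve with $(Y')^\top=-Y^\top+O(e^{-s/2})$, then $\int^\infty|Y'|\,ds<\infty$.
\end{proposition}

\begin{proof}
Call a positive definable function of $s$ a \emph{gauge} if it is integrable at infinity. All statements below are for large $s$. The speed of a bounded definable curve is at most a gauge, since its coordinates are monotone. We also use the following principle. If a definable function $\Phi(x,s)\ge0$ is bounded by some gauge along each definable curve $x(s)$ in its domain, then it is bounded by a single gauge everywhere. To see this, select a curve on which $\Phi\ge\frac12\min\{1,\sup_x\Phi\}$.

\emph{Step 1: Reduction to two variables.} Every $C^1$ curve $y(s)\in S_s$ has normal velocity $n(y,s)=-H_s\nabla_yH/|\nabla_yH|^2$. By the principle, $|n|$ is bounded by a gauge. Put
\[
I(y)=\tfrac12|y|^2,\qquad J(y,s)=y\cdot n,\qquad v(y,s)=|y^\top|+e^{-s}.
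\]
It suffices to prove that $v$ is integrable along $Y$. Along any such curve,
\begin{equation}\label{Ider}
\frac d{ds}I(y)=y^\top\cdot y'+J(y,s).
\end{equation}
On $\mathcal A=\{(c,s):c\in I(S_s)\}$, select a definable $\Gamma(c,s)\in S_s\cap\{I=c\}$ at which $v$ is at most twice its infimum on that set. Put $v_0=v(\Gamma,s)$ and $J_0=J(\Gamma,s)$.

For a definable curve $y(s)\in S_s$, apply \eqref{Ider} to $y$ and to $\Gamma(I(y),s)$, and subtract. It follows that $|J(y,s)-J_0(I(y),s)|/v(y,s)$ is bounded by a gauge along $y$, and hence everywhere. From now on let $c=I(Y(s))$ and $v=v(Y(s),s)$ along the trajectory. By \eqref{Ider} and the hypothesis, there is a gauge $\varphi$ such that
\begin{equation}\label{cineq}
c'-J_0(c,s)\le-v^2+\varphi v,\qquad v_0(c,s)\le2v.
\end{equation}

For a definable curve $(a(s),s)\in\mathcal A$, applying \eqref{Ider} to $\Gamma(a(s),s)$ gives
\begin{equation}\label{aineq}
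|a'-J_0|\le\varphi_av_0
\end{equation}
with a gauge $\varphi_a$. Let $\Psi$ be a bounded definable $C^1$ function on an open definable subset of $\mathcal A$. Along such a curve, $\Psi_s+J_0\Psi_c=\frac d{ds}\Psi(a(s),s)+(J_0-a')\Psi_c$. So the principle gives a gauge $\varphi_\Psi$ with
\begin{equation}\label{Psiineq}
|\Psi_s+J_0\Psi_c|\le\varphi_\Psi\big(1+v_0|\Psi_c|\big).
\end{equation}

\emph{Step 2: Control functions.} Split $\mathcal A$ into finitely many graphs $\{c=a(s)\}$ and bands $\{a_1(s)<c<a_2(s)\}$. We arrange that on each band $\Gamma$ is $C^1$ and the coordinates of $\Gamma_c$ have constant signs. A suitable sum $\Lambda=\sum_i\pm\Gamma_i$ of the coordinates of $\Gamma$ is then bounded and satisfies
\[
\Lambda_c\ge|\Gamma_c|\ge1/v_0,
\]
because $\Gamma^\top\cdot\Gamma_c=1$. Enlarge $\varphi$ so that $\varphi\ge4\varphi_\Lambda$ for every band, and keep it fixed from now on. Refine the decomposition so that on each band either $v_0\ge8\varphi$ or $v_0<8\varphi$.

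On a band of the first kind take $\Psi=\Lambda$. While $(c(s),s)$ lies in it, we have $v\ge4\varphi$. So \eqref{cineq} and \eqref{Psiineq} give
\[
\frac d{ds}\Psi(c(s),s)\le\Lambda_c(-v^2+2\varphi v)\le-\frac{v^2}{2v_0}\le-\frac v4.
\]
A band of the second kind has width $O(\varphi)$, since $\Lambda$ is bounded and $\Lambda_c>1/(8\varphi)$. So $\Psi=(c-a_1(s))/\varphi(s)$ is bounded on it, and
\[
\frac d{ds}\Psi(c(s),s)\le\frac{-v^2+\varphi v}\varphi+9\varphi_\Psi\le-v+\varphi+9\varphi_\Psi.
\]

\emph{Step 3: Summation.} Fix a band. The function $\Psi$ is bounded and monotone in $c$. So it has limits $\Psi_1(s),\Psi_2(s)$ on the two sides of the band. These are bounded and definable, hence continuous and of finite total variation. By Dini's theorem, $\Psi$ extends continuously to the closed band.

On a finite interval of $s$, consider the maximal intervals during which $(c(s),s)$ lies in the band. If such an interval starts and ends on the same side, the increment of $\Psi$ is at most the variation of $\Psi_1$ or $\Psi_2$ on it, in absolute value. The crossings of the band are finite in number and alternate in direction. The sum of the increments over two consecutive crossings is bounded, in absolute value, by the variation of $\Psi_1$ and $\Psi_2$ over the time they span. After pairing the crossings, at most three intervals remain.

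Hence the sum of all increments is bounded independently of the interval of $s$. By Step 2, $v$ is integrable over the set of times spent in the band.

Finally, at almost every time spent on a graph $c=a(s)$ we have $c'=a'$. There \eqref{cineq} and \eqref{aineq} give $v\le\varphi+2\varphi_a$. Summing over the finitely many bands and graphs completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:shape}}
\begin{proof}
Let $\mathcal W=W$ in case (1) and $\mathcal W=V$ in case (2). We claim that, for some $\vartheta<2$ and all large $t$,
\begin{equation}\label{key}
\dot z=-\nabla\mathcal W+O\big(D^{-1/2}|\nabla\mathcal W|\big),\qquad
e^{-\vartheta D}\lesssim\mathcal W\lesssim|\nabla\mathcal W|.
\end{equation}

\emph{Case (1).} The first and last estimates follow from \eqref{Weq} and \eqref{lojW}. They give $-\dot W\sim|\nabla W|^2$, and therefore
\[
\Big|\frac d{dt}g(D)\Big|\lesssim g(D)|\dot z|\lesssim|\nabla W|^2\lesssim-\dot W.
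\]
Both $W$ and $g(D)$ tend to $0$, so integration yields $g(D)\lesssim W$. Thus \eqref{key} holds for every $\vartheta\in(\theta,2)$.

\emph{Case (2).} Choose $\vartheta<\vartheta_1<\min(\theta,2)$ and $\delta>0$ with $e^{-\vartheta D}\le t^{-1-\delta}$ for large $t$. By Lemmas \ref{lem:force} and \ref{lem:rem}, $\dot z=-\nabla V+O(e^{-\vartheta_1D})$. Hence
\[
\int_{t_0}^\infty|\dot z|^2dt\le2V(z(t_0))+C\int_{t_0}^\infty e^{-2\vartheta_1D}dt.
\]
For large $t_0$ put $D_0=D(z(t_0))$ and $t_1=e^{\vartheta D_0}>t_0$. Then $D(z(t_1))\ge(1+\delta)D_0$. So there is a first time $t_*\in(t_0,t_1)$ with $|z(t_*)-z(t_0)|=1$. Splitting the last integral at $t_*$, we get
\[
1\le t_*\int_{t_0}^{t_*}|\dot z|^2dt\le2t_*V(z(t_0))+Ct_1^2e^{-2\vartheta_1D_0}+Ct_*^{-2\delta}.
\]
The last two terms tend to $0$ as $t_0\to\infty$. Therefore $V(z(t_0))\ge\frac14e^{-\vartheta D_0}$. Together with \eqref{lojV}, this proves \eqref{key}.

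\emph{Conclusion.} Put $\mathcal L=-\log\mathcal W(z(t))$. By \eqref{key} and $\mathcal W\lesssim e^{-D}$,
\begin{equation}\label{DL}
D-C\le\mathcal L\le\vartheta D+C,\qquad
|\dot z|\lesssim\frac{|\nabla\mathcal W|^2}{\mathcal W}\sim\dot{\mathcal L}.
\end{equation}
So we may use $s=\log\mathcal L$ as the time variable, and $Y(s)=z/\mathcal L$ is bounded. For a suitable $M$ and large $s$, it lies on
\[
S_s=\big\{y:\ |y|<M,\ D(y)>\tfrac12,\ \mathcal W(e^sy)=\exp(-e^s)\big\}.
\]
By Lemma \ref{lem:loj}, $\nabla\mathcal W(e^sy)\ne0$ on $S_s$ for large $s$. We have
\[
Y'=-Y+\dot z/\dot{\mathcal L}.
\]
The last term is bounded by \eqref{DL}, and its tangential part is $O(D^{-1/2})=O(e^{-s/2})$ by \eqref{key}. Proposition \ref{prop:length} shows that $z/\mathcal L$ converges to some $Y_\infty$. By \eqref{DL}, $1/\vartheta\le D(Y_\infty)\le1$. In both cases this gives $\frac2{p+1}\le D(Y_\infty)\le1$.

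It remains to show that $\mathcal L/\log t\to1$. From $-\dot{\mathcal W}\gtrsim\mathcal W^2$ we get $\mathcal L\ge\log t-C$. Conversely, fix $\epsilon\in(0,1)$, and let $t'<t$ satisfy $\mathcal L(t')=(1-\epsilon)\mathcal L(t)$. Since $Y_\infty\ne0$, for large $t$ we have
\[
1\le|z(t)-z(t')|^2\le t\int_{t'}^t|\dot z|^2\lesssim t\,\mathcal W(z(t')).
\]
Thus $(1-\epsilon)\mathcal L(t)\le\log t+C$. Hence $z(t)/\log t\to Y_\infty$.
\end{proof}

\end{document}
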